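\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{fact}[thm]{Fact}

\newcommand{\K}{\mathbf{K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\lea}{\le_{\K}}
\newcommand{\les}{\le^{\ast}}
\newcommand{\tl}{\vartriangleleft}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\sea}{\mathfrak{C}}
\newcommand{\Ll}{\mathbb{L}}

\title[Upward categoricity from a successor]{Upward categoricity from a successor in arbitrary abstract elementary classes}
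\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shelah's categoricity conjecture predicts that an abstract elementary class (AEC) categorical in one cardinal above the Hanf number is categorical in all of them. The statement was recently proved with an unspecified threshold in place of the Hanf number, and its downward half was shown to fail at the Hanf number under the continuum hypothesis. We prove the upward half from a successor, in ZFC and with the conjectured threshold:

\begin{thm}
If an AEC $\K$ is categorical in a successor cardinal $\lambda > \beth_{(2^{\LS(\K)})^+}$, then $\K$ is categorical in every cardinal above $\lambda$. Moreover $\K_{\ge \lambda}$ has amalgamation and is $\lambda$-tame.
\end{thm}

No amalgamation, tameness, absence of maximal models, or cardinal arithmetic is assumed. For a sentence of $\Ll_{\omega_1,\omega}$ the same holds with the threshold $\beth_{\omega_1}$.
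\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Grossberg and Vasey \cite{GV17} showed that the proposed definitions of superstability agree for stable abstract elementary classes (AECs) that are tame and have a monster model. A principal use of such a theory is the study of categoricity. In that problem tameness and amalgamation are not given. They are conjectured to follow from categoricity, see \cite[Conjecture 1.5]{GV06} and \cite[2.3]{Gro02}. The main test question is the following.

\begin{notation}
For an AEC $\K$, let $H_1 := \beth_{(2^{\LS(\K)})^+}$.
\end{notation}

\begin{conjecture}[Shelah, N.4.3 in \cite{She09}]\label{conj}
If $\K$ is categorical in some $\lambda \ge H_1$, then $\K$ is categorical in all $\lambda' \ge H_1$.
\end{conjecture}

The older conjecture for a sentence of $\Ll_{\omega_1,\omega}$ has $\beth_{\omega_1}$ in place of $H_1$. For arbitrary AECs, the best results to date are in two recent preprints:

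\begin{fact}\label{state} \
\begin{enumerate}
\item\label{state-1} \cite{OAI26a} Conjecture \ref{conj} holds when $H_1$ is replaced by some cardinal depending only on $\LS(\K)$.
\item\label{state-2} \cite{OAI26b} Under the continuum hypothesis, there is an AEC with $\LS(\K)=\aleph_0$ that is categorical on a tail of cardinals but not in $H_1$.
\end{enumerate}
\end{fact}

The proof of (\ref{state-1}) starts from categoricity in a proper class of cardinals and gives no bound on the threshold. By (\ref{state-2}), the downward half of Conjecture \ref{conj} is not provable, even from a successor. What remains at the conjectured threshold is the upward half. We prove it from a successor.

\medskip

\textbf{Theorem \ref{main}.}
Let $\K$ be an AEC categorical in a successor cardinal $\lambda$. Assume either that $\lambda>H_1$, or that $\LS(\K)=\aleph_0$, $\K$ has arbitrarily large models, and $\lambda>\beth_{\omega_1}$. Then $\K$ is categorical in every $\lambda'\ge\lambda$.

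\medskip

\textbf{Corollary \ref{main-tame}.}
Under the same hypotheses, $\K_{\ge\lambda}$ has a monster model and is $\lambda$-tame.

\medskip

\textbf{Corollary \ref{main-sentence}.}
A sentence of $\Ll_{\omega_1,\omega}$ in a countable vocabulary that is categorical in a successor $\lambda>\beth_{\omega_1}$ is categorical in every $\lambda'\ge\lambda$.

\medskip

\begin{remark}
Corollary \ref{main-tame} says that the standing hypotheses of \cite{GV17} hold from the categoricity cardinal on.
\end{remark}

\begin{remark}
We do not prove the upward transfer from a limit cardinal. Section \ref{future} records where the successor hypothesis is used.
\end{remark}

Earlier transfers with an explicit threshold need additional assumptions. Makkai and Shelah \cite{MS90} and Boney \cite{Bon14} start from a successor above a strongly compact cardinal. Shelah \cite{She99} goes down from a successor assuming amalgamation. Grossberg and VanDieren \cite{GV06} go up from a successor assuming tameness and a monster model; Theorem \ref{main} removes both assumptions for $\lambda>H_1$. Vasey \cite{Vas19}, building on work with Shelah \cite{SV24}, proves Conjecture \ref{conj} from amalgamation and the weak generalized continuum hypothesis. Esp\'indola \cite{Esp23} has announced the full conjecture, but that statement conflicts with Fact \ref{state}(\ref{state-2}), as discussed in \cite{OAI26b}. Some lower bound on $\lambda$ is needed, by the examples of Hart and Shelah \cite{HS90}. None of these results is used in our proof.

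The proof follows Shelah's method of excellence \cite{She83}: if automorphisms of the boundaries of $n$-dimensional cubes of models extend in one cardinal for all $n$, then they extend in all larger cardinals. In \cite{OAI26a} such an extension property is obtained at cardinals closed under the bounds arising in the construction. Here it is needed below $\lambda$, and we obtain it at $\beth_{\omega^2}(\LS(\K))$. There are three main steps.

\begin{enumerate}
\item Categoricity gives an Ehrenfeucht--Mostowski blueprint whose models do not depend on the order of the index set, coherently over all subsets (Theorem \ref{symmetric}). This is where the Hanf number enters.
\item For any such blueprint, automorphisms of boundaries extend (Theorem \ref{boundary}). The point is that an infinite \emph{free} sequence can replace an indiscernible one, and extracting it costs only $\omega$ successor steps (Lemma \ref{stretch}).
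\item Embeddings of cubes that extend to isomorphisms are closed under unions of chains (Theorem \ref{continuity}). We amalgamate many copies of a counterexample to get a counterexample of smaller dimension, and finally one between two models of size $\lambda$.
\end{enumerate}

Several ingredients are borrowed. Lemma \ref{elementary} is a variant of results of Shelah \cite[Chapter IV]{She09} and Kueker \cite{Kue08}; see also \cite{BV15}. The analysis of grids in Section \ref{sym-sec} imitates Poizat's theory of pairs \cite{Poi83}. The two rank arguments descend from Morley's omitting types theorem \cite{Mor65}, and the use of independence to lower a Hanf number recalls \cite{HrS91}. The computation in Lemma \ref{stretch} is a cubical form of Moore's proof that simplicial groups are Kan complexes \cite{May67}. The final argument with a minimal type and Vaughtian pairs is that of \cite{She99, GV06}.

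We assume only the basics of AECs, as in \cite{Bal09}. Hypothesis \ref{hyp} is in force from Section \ref{types-sec} to Lemma \ref{universal}.

\section{Preliminaries}

Throughout, $\K$ is an AEC and $\kappa:=\LS(\K)$. A class \emph{has a monster model} if it has amalgamation, joint embedding, and arbitrarily large models. Tuples may be infinite, and we often identify a set with an enumeration of it. When we add fresh points to a linear order, or amalgamate linear orders over a common suborder, the order is extended arbitrarily unless we say otherwise.

\subsection{Blueprints}

\begin{defin}
A \emph{blueprint} is a functor $\Phi$ from linear orders (including the empty one) and order embeddings to $\K$ and $\K$-embeddings, taking inclusions to inclusions, such that:
\begin{enumerate}
\item $\Phi(I)$ is the union of the $\Phi(s)$ for finite $s\subseteq I$, and $|I|\le\|\Phi(I)\|\le|I|+\kappa$.
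\item $\Phi(J)\cap\Phi(J')=\Phi(J\cap J')$ for $J,J'\subseteq I$.
\end{enumerate}
\end{defin}

\begin{fact}
If $\K$ has a model of size at least $H_1$, then it has arbitrarily large models. If $\K$ has arbitrarily large models, then it has a blueprint.
\end{fact}
\begin{proof}
The first statement, and the existence of a functor $\Phi_0$ satisfying (1), are standard; see \cite{Bal09} and \cite[IV.0.9]{She09}. Let $\Phi(I):=\Phi_0((1+I)\times\mathbb{Q})$, with the lexicographic order. Suppose $x\in\Phi_0(s)\cap\Phi_0(s')$ with $s,s'$ finite, and work in a countable dense suborder. The pointwise stabilizers of $s$ and $s'$ in $\operatorname{Aut}(\mathbb{Q})$ generate that of $s\cap s'$, so the latter fixes $x$. Hence $x\in\Phi_0(L)$ for every dense suborder $L$ without endpoints that contains $s\cap s'$. This gives (2).
\end{proof}

For $X\subseteq\Phi(I)$, let $\supp X$ be the least $J$ with $X\subseteq\Phi(J)$. An isomorphism $f:\Phi(I)\to\Phi(I')$ \emph{matches} $J$ with $J'$ if $f[\Phi(J)]=\Phi(J')$. A set is \emph{closed} under an automorphism if it is matched with itself. For $\nu\ge\kappa$, any subsets of $I$ and $I'$ of size at most $\nu$ are contained in a matched pair of size at most $\nu$. Intersections of closed sets, and unions of chains of closed sets, are closed.

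\subsection{Back-and-forth}

We write $(M,a)\equiv^\nu(N,b)$ if $a\mapsto b$ belongs to a back-and-forth system for tuples of length at most $\nu$. For $a$ of length at most $\nu$, this is $\Ll_{\infty,\nu^+}$-equivalence. Going back and forth $\omega$ times gives:

\begin{fact}\label{bf}
Let $\nu\ge\kappa$, let $a$ have length at most $\nu$, and assume $(\Phi(I),a)\equiv^\nu(\Phi(I'),b)$. Then $a\mapsto b$ extends to an isomorphism $\Phi(J)\to\Phi(J')$, where $J\subseteq I$ and $J'\subseteq I'$ have size at most $\nu$ and contain any prescribed sets of size at most $\nu$. If $I=I'$, we can take $J=J'$, and use the same $J$ for finitely many such maps.
\end{fact}

\section{Types in the categoricity cardinal}\label{types-sec}

\begin{hypothesis}\label{hyp} \
\begin{enumerate}
\item Either $H=H_1$, or $\kappa=\aleph_0$ and $H=\beth_{\omega_1}$.
\item $\K$ is categorical in $\lambda=\chi^+$, where $\chi\ge H$.
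\item $\Phi$ is a blueprint for $\K$.
\end{enumerate}
\end{hypothesis}

\begin{lem}\label{elementary}
If $M\lea N$ are in $\K_\lambda$ and $a$ is a tuple of $M$ of length at most $\chi$, then $(M,a)\equiv^\chi(N,a)$.
\end{lem}
\begin{proof}
We first note a property of the lexicographic order on ${}^{<\omega}\lambda$. Every $\delta<\lambda$ has an increasing map $c$ onto a prefix-free subset of ${}^{<\omega}\chi$. Indeed, write $\delta$ as a sum of at most $\chi$ smaller ordinals, use induction, and prefix each code by the number of its summand. Given $\chi\le\gamma<\delta$, replace each letter $\xi\in[\gamma,\delta)$ by the word $\gamma{}^\frown c(\xi)$. This embeds ${}^{<\omega}\delta$ into ${}^{<\omega}(\gamma+1)$ over ${}^{<\omega}\gamma$.

Let $\sim_\alpha$ be the usual $\alpha$th approximation to $\equiv^\chi$. We show by induction that embeddings in $\K_\lambda$ preserve $\sim_\alpha$. Only the successor step needs proof, so assume it for $\alpha$. Since linear orders amalgamate, the $\sim_\alpha$-class of a tuple in $\Phi(I)$, for $|I|=\lambda$, is preserved by order isomorphisms of its support.

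Call $Y\subseteq M$ of size at most $\chi$ \emph{settled in $M$} if, whenever $M\lea N\in\K_\lambda$ and $b$ is a tuple of $N$ of length at most $\chi$, there is $b'$ in $M$ with $Yb\sim_\alpha Yb'$. This passes to subsets of $Y$ and to extensions of $M$ in $\K_\lambda$.

Every $Y$ is settled in some extension. Otherwise build a continuous chain $\seq{M_i:i<\lambda}$ in which $M_{i+1}$ realizes a $\sim_\alpha$-class over $Y$ omitted by $M_i$. Identify its union with $\Phi({}^{<\omega}\lambda)$, and pick $\gamma\in[\chi,\lambda)$ with $Y\subseteq\Phi({}^{<\omega}\gamma)$. Every class over $Y$ realized in the union is realized in $\Phi({}^{<\omega}(\gamma+1))$. This model has size $\chi$, so it lies in some $M_i$, a contradiction.

A model of size $\lambda$ has a cofinal family of $\lambda$ subsets of size $\chi$. So a chain of length $\lambda$ produces a model in $\K_\lambda$ in which all such subsets are settled. By categoricity this is true of every model in $\K_\lambda$, which gives the statement for $\alpha+1$.
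\end{proof}

For $|I|\le\lambda$ and $a$ in $\Phi(I)$ of length at most $\chi$, the \emph{type} of $a$ is the $\equiv^\chi$-class of $(\Phi(I'),a)$, where $I'\supseteq I$ has size $\lambda$. By Lemma \ref{elementary}, it does not depend on $I'$ and is preserved by order isomorphisms of the support. Directly from the definition:

\begin{remark}\label{realize}
If $|I'|=\lambda$ and $a'$ in $\Phi(I')$ has the type of $a$, then for every $b$ there is $b'$ in $\Phi(I')$ such that $a'b'$ has the type of $ab$.
\end{remark}

\begin{defin}
Let $J$ be a linear order with pairwise disjoint convex subsets $u_i+v_i$. A bijection $\pi$ from $J$ onto a linear order is a \emph{switch} if it reverses exactly the pairs in the sets $u_i\times v_i$. Put $u:=\bigcup_i u_i$ and $v:=\bigcup_i v_i$. Then $\pi$ is increasing on $J\setminus u$ and on $J\setminus v$, so it induces a map on $\Phi(J\setminus u)\cup\Phi(J\setminus v)$. We call this a \emph{switch map}. Order isomorphisms are the case $u=v=\emptyset$.
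\end{defin}

The next lemma is the usual failure of the order property.

\begin{lem}\label{switch}
If $|J|<H$, then switch maps preserve types.
\end{lem}
\begin{proof}
Let $\nu:=|J|+\kappa$ and $\rho:=2^\nu$. Take a linear order $R$ of size $\rho^+$ with a subset $R_0$ of size $\rho$ over which $R$ realizes $\rho^+$ cuts. Replace each $u_i+v_i$ in $J$ by the lexicographic product $R\times(u_i+v_i)$. For $x\in R$, let $a_x$ enumerate the copy of $\Phi(J\setminus v)$ that uses $\{x\}\times u$, and let $b_x$ enumerate the copy of $\Phi(J\setminus u)$ that uses $\{x\}\times v$. Then $a_xb_y$ has the type of the domain of the switch map if $x\le y$, and the type of its image if $x>y$.

If these types differ, then the model of size $\lambda$ realizes $\rho^+$ types of $\nu$-tuples over a set of size $\rho$. But that model is $\Phi(\lambda)$, and a well-ordered set of size $\rho$ has only $\rho$ cuts. So there are at most $\rho^\nu=\rho$ such types.
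\end{proof}

\section{A symmetric blueprint}\label{sym-sec}

\begin{defin}\label{sym-def}
A blueprint $\Psi$ is \emph{symmetric} if for every bijection $\pi:I\to I'$ between linear orders there is an isomorphism $\theta_\pi:\Psi(I)\to\Psi(I')$, in such a way that:
\begin{enumerate}
\item $\theta_\pi=\Psi(\pi)$ if $\pi$ is increasing.
\item $\theta_\pi$ extends $\theta_{\pi\rest J}:\Psi(J)\to\Psi(\pi[J])$ for all $J\subseteq I$.
\end{enumerate}
We do not ask that $\theta_{\pi\pi'}=\theta_\pi\theta_{\pi'}$.
\end{defin}

We will define $\theta_\pi$ for finite $I$ by induction on $|I|$. The work is to show that the maps already defined on the proper subsets of $I$ jointly preserve enough structure. This is Lemma \ref{faces}.

\subsection{Grids}

Fix a strong limit cardinal $\vartheta\in(\kappa,H)$. In this subsection, \emph{small} means of size less than $\vartheta$.

\begin{defin}
A linear order $Q$ of size at most $\lambda$ is \emph{$\vartheta$-ample} if, for every small $r\subseteq Q$, every small linear order embeds into $Q$ above $r$ and also below $r$. An \emph{$m$-grid} (at scale $\vartheta$) is a structure
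\[
X=\Bigl(\Phi\bigl(\textstyle\sum_w Q_w\bigr),P_1,\dots,P_m\Bigr),\qquad P_j=\Phi\bigl(\textstyle\sum_{w_j=0}Q_w\bigr),
\]
where $w$ ranges over $\{-,0,+\}^m$ in lexicographic order and each \emph{block} $Q_w$ is $\vartheta$-ample.
\end{defin}

If $Q$ is $\vartheta$-ample, then $\Phi(Q)$ has the property in Remark \ref{realize} for small tuples. To see this, realize the required type in $\Phi(r+\lambda)$, where $r$ is the support of the parameters, and embed the new indices into $Q$ above $r$. Consequently:

\begin{remark}\label{ample-bf}
Let each of $Q,Q'$ be $\vartheta$-ample or of size $\lambda$. The small type-preserving maps from $\Phi(Q)$ to $\Phi(Q')$ form a back-and-forth system for small tuples.
\end{remark}

Consider small tuples $a,b$ in members of $\K$ expanded by unary predicates, and a small cardinal $\nu$. Write $a\equiv_{0,\nu}b$ if corresponding entries satisfy the same predicates and $a\equiv^\nu b$ holds in the underlying members of $\K$. Write $a\equiv_{k+1,\nu}b$ if for every $c$ of length at most $\nu$ there is $d$ with $ac\equiv_{k,\nu}bd$, and conversely. A \emph{level} is a pair $\ell=(k,\nu)$ with $k<\omega$ and $\nu$ small. Write $a\equiv b$, and call $a\mapsto b$ \emph{elementary}, if $a\equiv_\ell b$ at all levels. For structures, $X\equiv X'$ refers to the empty tuples.

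A \emph{switch map between $m$-grids} is one induced by a switch between small suborders that preserves the label $w$ of each index. We will prove:
\begin{equation}\tag*{$(\ast)_m$}
\text{Switch maps between $m$-grids are elementary.}
\end{equation}

Assume $(\ast)_m$ for the moment, and let $X$ be an $(m+1)$-grid. Let $A$ be its reduct without $P_{m+1}$. This is an $m$-grid with blocks $Q_{w-}+Q_{w0}+Q_{w+}$. Let $C$ be the substructure of $A$ on $P_{m+1}$. This is an $m$-grid with blocks $Q_{w0}$. By $(\ast)_m$, the relations $\equiv_\ell$ are the same whether computed in $C$ or in $A$. Call the indices in the blocks $Q_{w0}$ \emph{inner} and the others \emph{outer}.

Let $\rho\ge\kappa$ be small and let $x$ be a tuple in $\Phi(r\cup u)$, where $r$ is inner, $u$ is outer, and $x,r,u$ have size at most $\rho$. For $j<\rho^+$, make an inner copy $u^j$ of $u$ as follows. Copy $u\cap Q_{w+}$ into $Q_{w0}$ above $r\cap Q_{w0}$, and copy $u\cap Q_{w-}$ into $Q_{w0}$ below $r\cap Q_{w0}$. Put all lower copies below all upper copies, and give all these copies pairwise disjoint convex hulls. Let $x^j$ be the corresponding copy of $x$ in $\Phi(r\cup u^j)$. We call $\seq{x^j:j<\rho^+}$ a \emph{$\rho$-shadow} of $x$. It satisfies:
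\begin{equation}\label{shadow}
\text{if $b$ is in $C$ and $|b|\le\rho$, then $xb\equiv x^jb$ in $A$ for all but $\rho$ many $j$.}
\end{equation}
Indeed, for all but $\rho$ many $j$, the support of $b$ misses the convex hulls of the parts of $u^j$. Then two switches, one for the upper parts and one for the lower parts, take $x^jb$ to $xb$.

Now let $X'$ be another $(m+1)$-grid, with $A',C'$ as above. We allow the first $m$ predicates of $X'$ to have been renumbered. Fix $p<\omega$ and a small $\rho_0\ge\kappa$. Let $\rho_{k+1}:=2^{\rho_k^+}$, and write $\equiv_k$ for $\equiv_{k,\rho_p}$ computed in $A$ and $A'$. For $k\le p$, say that tuples $x,x'$ of length at most $\rho_0$ are \emph{$k$-tied} if there are small tuples $D$ in $C$ and $D'$ in $C'$ such that $D\equiv_{3k+2}D'$ and, for all $b$ in $C$ and $b'$ in $C'$ of length at most $\rho_k$,
\[
Db\equiv_{3k}D'b'\quad\text{implies}\quad xb\equiv_{3k}x'b'.
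\]

\begin{lem}\label{tied}
Assume $(\ast)_m$. If $x,x'$ are $p$-tied, then $x\equiv_{p,\rho_0}x'$ in $X$ and $X'$.
\end{lem}
\begin{proof}
Suppose $x,x'$ are $0$-tied. Then $x\equiv_0x'$. If an entry $b$ of $x$ lies in $C$, choose $b'\in C'$ with $Db\equiv_0D'b'$. Then $b'$ is the corresponding entry of $x'$. The converse is symmetric, so $x\equiv_{0,\rho_0}x'$ in $X$ and $X'$.

By symmetry, it remains to show that if $x,x'$ are $(k+1)$-tied by $D,D'$, and $y$ of length at most $\rho_0$ extends $x$, then $y$ is $k$-tied to an extension of $x'$.

Let $e=\seq{y^j}_j$ be a $\rho_k$-shadow of $y$. Choose $e'$ in $C'$ with $De\equiv_{3k+4}D'e'$. Choose a set $L$ of at most $\rho_{k+1}$ inner indices of $X'$ that contains $\supp e'$ and the inner part of $\supp x'$. We also require that every set of at most $\rho_k^+$ inner indices has a copy in $L$, preserving order and labels, over any subset of $L$ of size at most $\rho_k^+$. Let $E'$ enumerate $\Phi(L)$, and choose $E$ in $C$ with $DeE\equiv_{3k+3}D'e'E'$. Then $xE\equiv_{3k+3}x'E'$.

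The set $L$ together with all outer indices of $X'$ gives an $m$-grid. It contains $x'E'$ and is elementary in $A'$ by $(\ast)_m$. Choose $y'$ in it, extending $x'$, with $yE\equiv_{3k+2}y'E'$. The inner part of $\supp y'$ lies in $L$, so $E'$ contains a $\rho_k$-shadow $d'$ of $y'$.

We check that $E,E'$ witness that $y,y'$ are $k$-tied. Let $Eb\equiv_{3k}E'b'$. By the choice of $L$ there is $c'$ in $E'$ with $c'd'e'\equiv b'd'e'$. Let $c$ be the corresponding tuple in $E$. Then $be\equiv_{3k}b'e'\equiv c'e'\equiv_{3k}ce$. Applying (\ref{shadow}) to $e$ and to $d'$, we get $yb\equiv_{3k}yc$ and $y'c'\equiv y'b'$. Since $yc\equiv_{3k}y'c'$, it follows that $yb\equiv_{3k}y'b'$.
\end{proof}

\begin{lem}\label{grid-switch}
$(\ast)_m$ holds for all $m$.
\end{lem}
\begin{proof}
For $m=0$, use Lemma \ref{switch} and Remark \ref{ample-bf}. Assume $(\ast)_m$, and let $x\mapsto x'$ be a switch map between $(m+1)$-grids, induced by $\pi:J\to J'$. Fix $p$ and a small $\rho_0\ge|J|+\kappa$. Let $D,D'$ be $\rho_p$-shadows of $x,x'$, formed from $J$ and $J'$. Then $D\mapsto D'$ is part of a switch map between $m$-grids: the inner pieces of $J$ are switched once, and the outer pieces are switched in every copy. So $D\equiv D'$, and (\ref{shadow}) shows that $x,x'$ are $p$-tied. Apply Lemma \ref{tied}.
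\end{proof}

For the rest of this subsection, assume that $\vartheta$ is a limit of strong limit cardinals.

\begin{lem}\label{renumber}
If $X,X'$ are $m$-grids, then $X\equiv X'$ after any renumbering of the predicates.
\end{lem}
\begin{proof}
Without renumbering, this is $(\ast)_m$ for the empty map. We proceed by induction and consider $(m+1)$-grids, $m\ge1$. If the renumbering fixes $m+1$, then $A\equiv A'$ by induction. So the empty tuples are tied and Lemma \ref{tied} applies. It remains to treat the transposition of $m$ and $m+1$.

Fix a level $\ell=(k,\nu)$ and a strong limit $\vartheta'\in(\nu+\kappa,\vartheta)$. Let $S_1,\dots,S_5$ be copies of one small $\vartheta'$-ample order, and let $N$ be $\vartheta$-ample. Let $Y$ be the $(m+1)$-grid at scale $\vartheta'$ in which, for each value of the first $m-1$ coordinates, the nine blocks are
\[
N+S_1+N+S_2+S_3+S_4+N+S_5+N.
\]
Thus $P_m$ uses $S_2,S_3,S_4$, and $P_{m+1}$ uses $S_1,S_3,S_5$. By Lemma \ref{grid-switch} at scale $\vartheta'$, we have $X\equiv_\ell Y\equiv_\ell X'$ without renumbering.

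The reduct of $Y$ to $P_1,\dots,P_{m-1}$ is a grid at scale $\vartheta$. Switching $S_1$ with $S_2$, and then $S_4$ with $S_5$, gives a permutation of the small set $P_m\cup P_{m+1}$. It exchanges $P_m$ and $P_{m+1}$, and it is elementary in that reduct. Any partial isomorphism extending it also exchanges these two predicates. So $Y$ is $\equiv_\ell$-equivalent to its transposed version.
\end{proof}

\begin{lem}\label{faces}
Let $X,X'$ be $m$-grids with arbitrarily renumbered predicates. Let $f:\bigcup_jP_j\to\bigcup_jP_j'$ be a bijection that restricts to an isomorphism $P_j\to P_j'$ for each $j$. Then $a\equiv^\nu f(a)$ for all small $a$ and $\nu$.
\end{lem}
\begin{proof}
For every $k$, level $\ell$, and small $\rho\ge\kappa$, the following hold in $X$ and in $X'$. Here $a,b,x$ have length at most $\rho$, and $\equiv_\ell$ is computed without the predicate $P_k$.
\begin{enumerate}
\item[(a)] For all $a$ in $P_k$ and all $b$, there is $b'$ in $P_k$ with $ab\equiv_\ell ab'$.
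\item[(b)] For all $x$ there is $\seq{x^j:j<\rho^+}$ in $P_k$ such that, for every $b$ in $P_k$, some $j$ satisfies $xb\equiv_\ell x^jb$.
\end{enumerate}
For the last predicate of a grid, these follow from Lemma \ref{grid-switch} and (\ref{shadow}). Both statements are preserved by $\equiv$, so Lemma \ref{renumber} gives them for every predicate. By (a) and Remark \ref{ample-bf}, the inclusion of $P_k$ is elementary on small tuples for the other predicates.

We show by induction on $k\le m$ that $f$ is elementary on small subsets of $P_1\cup\dots\cup P_k$, when only the predicates $P_j$ with $j>k$ are kept. For $k=0$ this is Lemma \ref{renumber}, and $k=m$ gives the result.

Let $x$ be in $\bigcup_{j<k}P_j$ and $y$ in $P_k$, both of length at most $\rho$. Fix a level $\ell$ whose cardinal is at least $\rho$. Apply (b) in $X'$ to $x':=f(x)$, and let $B'$ list the entries of those $x'^j$ with $x'^j\equiv_\ell x'$. Then $B'\subseteq P_k'\cap\bigcup_{j<k}P_j'$. Let $B:=f^{-1}(B')$.

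By induction, $xB\equiv x'B'$ with the predicates $P_j$, $j\ge k$. So there is $y''$ in $P_k'$ with $xBy\equiv_\ell x'B'y''$. From now on drop $P_k$. Since $f\rest P_k$ is an isomorphism preserving the other predicates, $By\equiv B'f(y)$. Hence $B'y''\equiv_\ell B'f(y)$. Take $j$ given by (b) for $b=y''f(y)$. Then
\[
xy\equiv_\ell x'y''\equiv_\ell x'^jy''\equiv_\ell x'^jf(y)\equiv_\ell x'f(y).\qedhere
\]
\end{proof}

\subsection{Building the blueprint}

\begin{thm}\label{symmetric}
Under Hypothesis \ref{hyp}, $\K$ has a symmetric blueprint.
\end{thm}
\begin{proof}
Suppose nonempty linear orders $Q_v$ are given for words $v$ in $\{-,+\}$. For a linear order $t$, let $F(t):=\sum_wQ_{\bar w}$. Here $w$ ranges lexicographically over the finitely supported maps $t\to\{-,0,+\}$, and $\bar w$ is the word of nonzero values of $w$. This is a functor of $t$. If $|t|=m$ and the orders are ample, then $\Phi(F(t))$ is an $m$-grid with predicates $\Phi(F(t\setminus\{j\}))$, $j\in t$.

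An \emph{$n$-system} consists of orders $Q_v$ for $|v|\le n$, and isomorphisms $\theta_\pi:\Phi(F(t))\to\Phi(F(t'))$ for bijections $\pi$ between orders of size at most $n$. These must satisfy Definition \ref{sym-def} and commute with order isomorphisms of $t$ and $t'$, so finitely many of them determine the rest. A \emph{subsystem} is given by suborders to which all the $\theta_\pi$ restrict as isomorphisms. A system is \emph{$\vartheta$-ample} if its orders are.

\underline{Claim}: Let $\kappa<\vartheta'<\vartheta<H$ be limits of strong limit cardinals. If $Y$ is a subsystem of size at most $\kappa$ of a $\vartheta$-ample $n$-system, then $Y$ is contained in a $\vartheta'$-ample $(n+1)$-system.

\underline{Proof of Claim}: Add $\vartheta$-ample orders for the words of length $n+1$, and let $|t|=n+1$. For a permutation $\pi$ of $t$, let $f_\pi:=\bigcup_{j\in t}\theta_{\pi\rest(t\setminus\{j\})}$. This is a well-defined bijection by the intersection property of $\Phi$, and Lemma \ref{faces} applies to it.

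Let $\nu:=2^{\vartheta'}$. By a closure of length $(\vartheta')^+$, choose a $\vartheta'$-ample subsystem of the given $n$-system that has size at most $\nu$ and contains $Y$. Let $S$ be a $\vartheta'$-ample order of size at most $\nu$. Assign $S+\lambda+S$ to one word of length $n+1$ and $S$ to the others. Call the resulting functor $F'$, and let $a$ enumerate $\bigcup_j\Phi(F'(t\setminus\{j\}))$. By Lemma \ref{faces} and Remark \ref{ample-bf}, $a\equiv^\nu f_\pi(a)$ in $\Phi(F'(t))$.

By Fact \ref{bf}, we can replace the summand $\lambda$ by a subset so that each $f_\pi\rest a$ extends to an automorphism $\theta_\pi$ of $\Phi(F'(t))$. For $\pi$ the identity we take the identity. All the new orders are $\vartheta'$-ample. $\dagger_{\text{Claim}}$

Consider systems of size at most $\kappa$, and say that an $(n+1)$-system \emph{follows} an $n$-system if it contains a copy of it. Suppose there is no infinite sequence of systems each following the previous one. Then this relation has an ordinal rank. The rank is less than $(2^\kappa)^+$, since there are at most $2^\kappa$ isomorphism types. If $\kappa=\aleph_0$, the relation is analytic on codes for countable systems, so its rank is less than $\omega_1$ by the boundedness theorem for analytic well-founded relations \cite[31.1]{Kec95}.

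Let $\vartheta_\alpha:=\beth_{\omega^2\cdot(1+\alpha)}(\kappa)$. By the Claim and induction on $\alpha$, if $\vartheta_\alpha<H$ then every subsystem of size at most $\kappa$ of a $\vartheta_\alpha$-ample system has rank at least $\alpha$. Ample $0$-systems exist, so this contradicts the bound in either case of Hypothesis \ref{hyp}.

Hence there is an infinite sequence. Its direct limit gives orders $Q_v$ of size at most $\kappa$ for all $v$, and maps $\theta_\pi$ for all finite $\pi$. Let $\Psi(I):=\Phi(F(I))$, and define $\theta_\pi$ in general as the union of the $\theta_{\pi\rest s}$ over finite $s$.
\end{proof}

\section{Extending automorphisms}

From now on we fix a symmetric blueprint $\Psi$. This section makes no other use of categoricity.

\begin{defin}
An \emph{$n$-colored order} is a linear order $I$ with subsets $I_1,\dots,I_n$. The \emph{color} of $i\in I$ is $\{j:i\in I_j\}$. We call $I$ a \emph{$\nu$-cube} if each of the $2^n$ colors occurs exactly $\nu$ times. For colored $I$, we regard $\Psi(I)$ as expanded by predicates for its \emph{faces} $\Psi(I_j)$. For $D\subseteq I$, we write $(I,D)$ for the $(n+1)$-colored order with the extra subset $D$.
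\end{defin}

Inclusions of colored orders preserve order and colors, and isomorphisms of the models $\Psi(I)$ preserve faces. For $n=0$, a $\nu$-cube is just an order of size $\nu$.

If $\pi:I\to I'$ is a color-preserving bijection, then $\theta_\pi$ is an isomorphism. If $\pi$ is the identity on a common suborder $J$, then $\theta_\pi$ is the identity on $\Psi(J)$. We refer to the use of such a map as \emph{renaming} the indices outside $J$.

Fix $k\le n$, and let $\Gamma(I)$ be the group of automorphisms of $\Psi(I)$ that fix the first $k$ faces pointwise. Conjugation by $\theta_\pi$ takes $\Gamma(I)$ to $\Gamma(I')$.

\begin{lem}\label{stretch}
Let $\nu\ge\kappa$, and assume that each color occurs at least $(2^\nu)^{+\omega}$ times in $I$. Let $J\subseteq I$ have size at most $\nu$, and let $x,x'$ be tuples of $\Psi(J)$ that are conjugate under $\Gamma(I)$. Then they are conjugate under $\Gamma(I')$ for every cube $I'\supseteq J$ of size greater than $\nu$.
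\end{lem}
\begin{proof}
Let $\sigma\in\Gamma(I)$ send $x$ to $x'$. Put $\rho:=2^\nu$, and identify the set $\rho^{+\omega}$ with a subset of $I$. Choose distinct indices $i(s,c,\xi)$ of color $c$, for all finite $s\subseteq\rho^{+\omega}$, colors $c$, and $\xi<\nu$. Expand the colored order $I$ to a structure $\mathfrak{A}$, in a vocabulary of size $\nu$, by adding:
\begin{itemize}
\item constants for the elements of $J$;
\item functions ensuring that every substructure is closed under $\sigma$;
\item functions computing $i(s,c,\xi)$ from $s$, and the members of $s$ from $i(s,c,\xi)$;
\item for $y\in\Psi(p)$ and $z\in\Psi(q)$ with $p,q<\omega$, the relation on increasing tuples $\bar\imath,\bar\jmath$ stating that $\sigma$ sends the copy of $y$ on $\bar\imath$ to the copy of $z$ on $\bar\jmath$.
\end{itemize}

\underline{Step 1}: We extract an infinite free sequence.

Call a sequence from $\rho^{+\omega}$ \emph{free} if no term is in the substructure generated by the others. Give finite free sequences their rank in the tree of such sequences. Let $\rho_j:=\rho^{+(j+1)}$. Define \emph{large} sets recursively. The only large subset of the empty product is the whole set. A subset of $\prod_{j\le m}\rho_j$ is large if its section at $a_m$ is large for all but fewer than $\rho_m$ values of $a_m$. An intersection of $\rho$ large sets is large.

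The free tuples form a large set. Indeed, once the coordinates after $j$ are fixed, they generate together with $\rho^{+j}$ a substructure of size less than $\rho_j$. By induction on $\alpha<\rho^+$, for every $m$ the free $m$-tuples of rank at least $\alpha$ form a large set. At successor steps take a large section, and at limit steps intersect.

There are at most $\rho$ quantifier-free types of finite tuples. So we can choose an increasing sequence of quantifier-free types $p_m(a_0,\dots,a_{m-1})$, each realized by free tuples of rank at least $\alpha$ for every $\alpha<\rho^+$. They describe a structure $I^\ast\supseteq J$ generated by a free sequence $\seq{a_j:j<\omega}$. The added relations define $\sigma^\ast\in\Gamma(I^\ast)$. It sends $x$ to $x'$, and every substructure is closed under it.

For $i\in I^\ast$, let $d(i)$ be the set of $j$ such that $i$ is not generated by $\{a_l:l\ne j\}$. This set is finite. For finite $t\subseteq\omega$, the set $I^\ast(t):=\{i:d(i)\subseteq t\}$ is an intersection of substructures, so it is closed under $\sigma^\ast$. By freeness, the set $R_t:=\{i:d(i)=t\}$ contains all $i(\{a_j:j\in t\},c,\xi)$. So $R_t$ is a $\nu$-cube. Also $J\subseteq R_\emptyset$.

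\underline{Step 2}: We copy $\sigma^\ast$ to finite pieces of $I'$.

Let $T$ be a set of size $|I'|$ and let $R$ be a $\nu$-cube. After renaming indices outside $J$, we may assume that $I'$ is the disjoint union of $R_\emptyset$ and of copies $\{s\}\times R$, for nonempty finite $s\subseteq T$. For finite $t\subseteq T$, let $I'(t)$ consist of $R_\emptyset$ and the copies with $s\subseteq t$. Fix color-preserving bijections of $R$ with each $R_s$, $s\neq\emptyset$.

An injection $w:t\to\omega$ now gives a bijection $I'(t)\to I^\ast(w[t])$, which is the identity on $R_\emptyset$ and sends $\{s\}\times R$ to $R_{w[s]}$. Pulling back $\sigma^\ast$ along the corresponding $\theta$ gives $f_w\in\Gamma(I'(t))$. For $s\subseteq t$, the map $f_w$ extends $f_{w\rest s}$.

\underline{Step 3}: We combine the copies coherently.

Let $W_t$ be the free group on the injections $t\to\omega$. Restriction of injections induces homomorphisms $W_t\to W_s$ for $s\subseteq t$. We find $g_t\in W_t$ such that $g_t\rest s=g_s$ and $g_\emptyset$ is the generator of $W_\emptyset$. This suffices: evaluating $w$ as $f_w$ gives coherent automorphisms, whose union is in $\Gamma(I')$ and agrees with $\sigma^\ast$ on $\Psi(R_\emptyset)$.

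Suppose the $g_s$ are given for $s\subsetneq t$. Choose distinct numbers $m_b$, $b\in t$, that are not values of any injection occurring in these words. Let $W\le W_t$ be generated by the injections in which each $m_b$ can occur only as the value at $b$. Resetting the value at $b$ to $m_b$ defines an endomorphism $\varepsilon_b$ of $W$. These endomorphisms are idempotent and commute, and $\varepsilon_b$ does not change the restriction to $t\setminus\{b\}$.

Let $h_b\in W$ be obtained from $g_{t\setminus\{b\}}$ by extending each injection by $b\mapsto m_b$. Then $\varepsilon_bh_b=h_b$, and $\varepsilon_ch_b=\varepsilon_bh_c$ by coherence. Start with $g=1$, and for each $b\in t$ in turn replace $g$ by
\[
g\cdot(\varepsilon_bg)^{-1}\cdot h_b.
\]
The new element has $\varepsilon_b$-image $h_b$. If $\varepsilon_cg=h_c$, then the new element has $\varepsilon_c$-image $h_c(\varepsilon_bh_c)^{-1}\varepsilon_ch_b=h_c$. So at the end $\varepsilon_bg=h_b$ for all $b$, and we let $g_t:=g$.
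\end{proof}

\begin{notation}
Let $\mu:=\beth_{\omega^2}(\kappa)$. This is a strong limit cardinal of cofinality $\omega$. We have $(2^\nu)^{+\omega}<\mu$ for all $\nu<\mu$, and $\mu^{+\omega}<H$.
\end{notation}

\begin{lem}\label{ext-mu}
If $I\subseteq I'$, and both $I$ and $I'\setminus I$ are $\mu$-cubes, then every $\sigma\in\Gamma(I)$ extends to an element of $\Gamma(I')$.
\end{lem}
\begin{proof}
Here \emph{small} means of size less than $\mu$, and \emph{conjugate} refers to $\Gamma(I')$.

\underline{Claim 1}: Let $x,x'$ have length at most $\nu\in[\kappa,\mu)$. If they are conjugate over $\Psi(J)$ for every $J\subseteq I$ of size $(2^\nu)^{+\omega}$, then they are conjugate over $\Psi(I)$.

\underline{Proof of Claim 1}: Let $J\subseteq I$ be a $(2^\nu)^{+\omega}$-cube containing $I\cap\supp(xx')$. Then $(I',J)$ and $(I',I)$ color $\supp(xx')$ in the same way. Apply Lemma \ref{stretch} to these two colored orders, with the new face among those fixed pointwise. $\dagger_{\text{Claim 1}}$

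Call a small partial map \emph{compatible} if, for every small $J\subseteq I$, some element of $\Gamma(I')$ extends both this map and $\sigma\rest\Psi(J)$.

\underline{Claim 2}: Every small tuple $y$ is the domain of a compatible map.

\underline{Proof of Claim 2}: Let $y$ be in $\Psi(r\cup u)$, where $r\subseteq I$ and $\emptyset\ne u\subseteq I'\setminus I$, and $y,r,u$ have size at most $\nu\in[\kappa,\mu)$. Fix $v\subseteq I'\setminus I$ containing $u$ such that $v\setminus u$ is a $\nu$-cube.

Let $\rho=(2^{\nu_1})^+$ with $(2^\nu)^{+\omega}\le\nu_1<\mu$. Choose disjoint color-preserving copies $u^\alpha\subseteq I\setminus r$ of the set $u$, for $\alpha<\rho$. Choose $\sigma$-closed sets $Z^\alpha\supseteq r\cup u^\alpha$ of size at most $\nu$. By the $\Delta$-system lemma, we may assume that the $Z^\alpha$ have a root $R$ disjoint from all $u^\alpha$.

Let $\pi_\alpha:Z^\alpha\to R\cup v$ be a color-preserving injection that fixes $R$ and sends $u^\alpha$ onto $u$. The tuple $\theta_{\pi_\alpha}\sigma\theta_{\pi_\alpha}^{-1}(y)$ lies in $\Psi(R\cup v)$, so it has at most $2^\nu$ possible values. We may assume that it has a constant value $y_\rho$.

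Let $J\supseteq R$ be a $\sigma$-closed set of size less than $\rho$. Pick $\alpha$ with $Z^\alpha\cap J=R$. Extend $\pi_\alpha\cup\mathrm{id}_J$ to a color-preserving bijection $\pi:I\to I'$. Then $\theta_\pi\sigma\theta_\pi^{-1}\in\Gamma(I')$ extends $\sigma\rest\Psi(J)$ and sends $y$ to $y_\rho$.

It follows that, for $\rho<\rho'$ as above, $y_\rho$ and $y_{\rho'}$ are conjugate over every subset of $\Psi(I)$ of size less than $\rho$. By Claim 1 they are conjugate over $\Psi(I)$. Since $\rho'$ can be arbitrarily large below $\mu$, the map $y\mapsto y_\rho$ is compatible. $\dagger_{\text{Claim 2}}$

Now let $x\mapsto x'$ be compatible and let $y$ be small. By Claim 2 there is a compatible map $xy\mapsto x''y''$. Then $x''$ and $x'$ are conjugate over each small subset of $\Psi(I)$, hence over $\Psi(I)$. Applying a conjugating map to $y''$ gives a compatible extension of $x\mapsto x'$ to $y$. The same argument for $\sigma^{-1}$ extends the range. Since $\Psi(I')$ is a countable union of small sets, $\omega$ steps give the required automorphism.
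\end{proof}

\begin{thm}\label{boundary}
Let $\nu\ge\mu$, let $I$ be an $n$-colored $\nu$-cube, and let $k\le n$. Let $f$ be a map on $\bigcup_{j\le k}\Psi(I_j)$ that restricts to an automorphism of each of these faces, with its induced predicates. Then $f$ extends to an automorphism of $\Psi(I)$.
\end{thm}
\begin{proof}
First let $\nu=\mu$. By induction on $k$, we may assume that $f$ is the identity on the first $k-1$ faces. Apply Lemma \ref{ext-mu} to $f\rest\Psi(I_k)$ and $I_k\subseteq I$, colored by the other $n-1$ subsets.

Now use induction on $\nu>\mu$, for all $n$ simultaneously. Write $I$ as the union of a continuous chain $\seq{J_i:i<\nu}$ such that $J_i$ and $J_{i+1}\setminus J_i$ are $(|i|+\mu)$-cubes, and $f$ maps $\Psi(J_i\cap I_j)$ onto itself for $j\le k$. Build an increasing continuous chain of automorphisms of the $\Psi(J_i)$ that agree with $f$. At a successor step, apply the induction hypothesis to $(J_{i+1},J_i)$, prescribing the previous automorphism on the new face.
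\end{proof}

\begin{cor}\label{ext}
Let $\mu\le\nu\le\nu'$. Let $A\subseteq A'$ and $B\subseteq B'$, where $A,B$ are $\nu$-cubes and $A'\setminus A$, $B'\setminus B$ are $\nu'$-cubes. Then every isomorphism $\Psi(A)\to\Psi(B)$ extends to an isomorphism $\Psi(A')\to\Psi(B')$.
\end{cor}
\begin{proof}
By symmetry of $\Psi$, we may assume that $A=B$ and $A'=B'$. Pass from $A$ to $A'$ by a continuous chain in which each $A_{i+1}\setminus A_i$ is an $|A_i|$-cube. Apply Theorem \ref{boundary} to each $(A_{i+1},A_i)$.
\end{proof}

\section{Extendible embeddings}

Our next goal is to show that every $\K$-embedding $\Psi(A)\to\Psi(B)$ with $|A|\ge\lambda$ is the restriction of an isomorphism between such models. The induction on $|A|$ requires colored orders.

\begin{defin}
Let $A,B$ be $n$-colored orders. A map $e:\Psi(A)\to\Psi(B)$ is \emph{extendible} if it extends to an isomorphism $\Psi(A')\to\Psi(B')$ for some cubes $A'\supseteq A$ and $B'\supseteq B$ of size at least $\mu$. A cardinal is \emph{low} if it lies in $[\mu,\mu^{+\omega})$. The map $e$ is \emph{locally extendible} if $e\rest\Psi(J)$ is extendible whenever $J\subseteq A$ and $|J|<\mu^{+\omega}$.
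\end{defin}

\begin{remark}\label{room}
Let $e$ be extendible, let $S$ be the support of its image, and let $\nu\ge|A|+\mu$. Then $e$ extends to an isomorphism $\Psi(A')\to\Psi(B')$ for \emph{any} $A'\supseteq A$ and $B'\supseteq S$ such that $A'\setminus A$ and $B'\setminus S$ are $\nu$-cubes. To see this, cut a witness down to matched cubes of size at most $\nu$, add $\nu$-cubes by Corollary \ref{ext}, and rename.

In particular, extendibility depends only on the colored orders $A$ and $S$. Taking $\nu$ large, we also see that if $e'$ is extendible, then $e'e$ is extendible if and only if $e$ is.
\end{remark}

\begin{lem}\label{plain}
Let $n=0$ and $|A|\ge\lambda$. Then every $\K$-embedding $\Psi(A)\to\Psi(B)$ is locally extendible.
\end{lem}
\begin{proof}
Restrict to index sets of size $\lambda$ containing the given $J$ and the relevant supports. Then apply Lemma \ref{elementary} and Fact \ref{bf}.
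\end{proof}

\begin{thm}\label{continuity}
Let $\nu$ be low. Let $A=\bigcup_{i<\delta}A_i$ be an increasing union of $n$-colored orders, where $A_0$ is a $\nu$-cube and $|A|=\nu$. If $e:\Psi(A)\to\Psi(B)$ is extendible on each $\Psi(A_i)$, then $e$ is extendible.
\end{thm}
\begin{proof}
We may assume that $\delta<\nu^+$ is a limit ordinal. We use induction on $\delta$, for all $n$ and $\nu$. For fixed $\delta$, we use induction on $n$, for all $\nu$.

Identify $A$ and the support of the image with subsets of one $\nu^+$-cube. By Remark \ref{room}, each $e\rest\Psi(A_i)$ extends to an automorphism $\sigma_i$ of its model. Restrict all the $\sigma_i$ to a closed $\nu$-cube $Z\supseteq A$.

\underline{Step 1}: We amalgamate copies of this configuration.

We construct a set $T$, disjoint $\nu$-cubes $Z_t$ for finite $t\subseteq T$, and increasing chains of $\nu$-cubes $\seq{A_{i,t}:i<\delta}$ inside $Z_t$. They will be $n'$-colored, where $n':=\max(n-1,0)$. Write $Z(t):=\bigcup_{s\subseteq t}Z_s$ and $A_i(t):=\bigcup_{s\subseteq t}A_{i,s}$. We also construct automorphisms $\sigma_i^t$ of $\Psi(Z(t))$ such that:
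\begin{equation}\label{thread}
\sigma_i^t\supseteq\sigma_i^s\text{ for }s\subseteq t,\qquad\text{and}\qquad\sigma_j^t=\sigma_i^t\text{ on }\Psi(A_i(t))\text{ for }i<j.
\end{equation}

The construction begins as follows.
\begin{itemize}
\item If $n=0$, let $|T|=\lambda$, $Z_\emptyset:=Z$, $A_{i,\emptyset}:=A_i$, and $\sigma_i^\emptyset:=\sigma_i$.
\item If $n>0$, let $|T|=\nu^+$. Let $Z_\emptyset$ be the $n$th distinguished subset of $Z$, with $A_{i,\emptyset}:=A_i\cap Z_\emptyset$ and $\sigma_i^\emptyset:=\sigma_i\rest\Psi(Z_\emptyset)$. For each $b\in T$, let $(Z(\{b\}),A_i(\{b\}),\sigma_i^{\{b\}})_{i<\delta}$ be a copy of $(Z,A_i,\sigma_i)_{i<\delta}$ over $Z_\emptyset$.
\end{itemize}
For each remaining $t$, reserve a fresh $\nu^+$-cube $\Omega_t$ and a $\nu$-cube $A_t\subseteq\Omega_t$, and put $A_{i,t}:=A_t$. Fix a linear order on all these indices extending the given ones.

Suppose the construction is done for the proper subsets of $t$, and let $Z^-:=\bigcup_{s\subsetneq t}Z_s$. Let $\partial_j:=\bigcup_{b\in t}\sigma_j^{t\setminus\{b\}}$. By induction on $j<\delta$, we choose automorphisms $\sigma_j^t$ of $\Psi(Z^-\cup\Omega_t)$ satisfying (\ref{thread}). For the moment, add the sets $Z(t\setminus\{b\})$, $b\in t$, to the coloring, and call the corresponding faces \emph{new}. Then $A_0(t)$ and $Z^-\cup A_t$ are $\nu$-cubes. By Theorem \ref{boundary}, $\partial_j$ extends to an automorphism of $\Psi(Z^-\cup A_t)$. For $j=0$, forget the new faces and extend this by Corollary \ref{ext}.

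For $j>0$, let $A^\ast:=\bigcup_{i<j}A_i(t)$ and $e_j:=\bigcup_{i<j}\sigma_i^t\rest\Psi(A_i(t))$. Each map in this union is extendible for the enlarged coloring, as we see by restricting $\sigma_i^t$ to a closed set of size $\nu$. So $e_j$ is extendible. When $j$ is a limit, this uses the induction hypothesis for $j<\delta$.

Form $Z^+$ from $Z^-\cup A_t$ and the support of the image of $e_j$ by adding $\nu$ fresh indices of each color. By Remark \ref{room} and Corollary \ref{ext}, there are automorphisms $g\supseteq e_j$ and $g'\supseteq\partial_j$ of $\Psi(Z^+)$. By (\ref{thread}) for the sets $t\setminus\{b\}$, the map $g^{-1}g'$ is the identity on the intersection of $\Psi(A^\ast)$ with each new face. Apply Theorem \ref{boundary} to the $\nu$-cube $(Z^+,A^\ast)$. It gives an automorphism $g''$ that equals $g^{-1}g'$ on the new faces and is the identity on $\Psi(A^\ast)$. Then $gg''$ extends both $\partial_j$ and $e_j$. Forget the new faces, rename the fresh indices into $\Omega_t$, and apply Corollary \ref{ext} to obtain $\sigma_j^t$.

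Finally, choose $Z_t\subseteq\Omega_t$ of size $\nu$, containing $A_t$, such that $Z^-\cup Z_t$ is closed under all $\sigma_j^t$. This completes the construction.

\underline{Step 2}: We recover $e$.

Let $Z(T)$, $A_i(T)$ and $\sigma_i^T$ be the unions over all $t$. Let $e^T:=\bigcup_i\sigma_i^T\rest\Psi(A_i(T))$. This is a $\K$-embedding by the chain axioms.

If $n=0$, then the domain of $e^T$ has size $\lambda$ and $e^T\supseteq e$. So $e$ is extendible by Lemma \ref{plain}.

If $n>0$, then $A_0(T)$ and $Z(T)$ are $(n-1)$-colored $\nu^+$-cubes. By induction on $n$, the map $e^T$ extends to an isomorphism $h$ between the models of two cubes. Choose $\nu$-cubes $C\supseteq A\cap Z_\emptyset$ and $D\supseteq Z_\emptyset$ matched by $h$. As $|T|=\nu^+$, there is $b\in T$ such that $C$ misses $\bigcup_iA_{i,\{b\}}$ and $D$ misses $Z_{\{b\}}$. Choose matched sets $C'\supseteq C\cup\bigcup_iA_{i,\{b\}}$ and $D'\supseteq D\cup Z_{\{b\}}$ such that $C'\setminus C$ and $D'\setminus D$ are $\nu$-cubes. Then $h$ restricts to an isomorphism between the models of the $n$-colored cubes $(C',C)$ and $(D',D)$. It witnesses that the $b$th copy of $e$ is extendible.
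\end{proof}

By induction on $|A\setminus A_0|$, we deduce:

\begin{cor}\label{finite-char}
Let $\nu$ be low, let $A_0\subseteq A$ be a $\nu$-cube, and let $|A|=\nu$. If $e$ is extendible on $\Psi(A_0\cup s)$ for every finite $s\subseteq A$, then $e$ is extendible on $\Psi(A)$.
\end{cor}

We also need finite character for the coloring of the target.

\begin{lem}\label{base}
Let $\nu$ be low, let $C$ and $A\setminus C$ be $\nu$-cubes with $C\subseteq A$, and let $e:\Psi(A)\to\Psi(B)$ be extendible. Let $S_0:=\supp e[\Psi(C)]$. Call $D\subseteq B$ a \emph{base} if $e$ is extendible from $(A,C)$ to $(B,D)$. Then $D\supseteq S_0$ is a base if and only if $S_0\cup s$ is a base for every finite $s\subseteq D$.
\end{lem}
\begin{proof}
We may assume that $|B|=\nu$. It suffices to prove two statements about a continuous increasing chain $\seq{D_i:i\le\delta}$ of supersets of $S_0$, where $\delta<\nu^+$. First, if $D_\delta$ is a base then so is $D_0$. Second, if $\delta$ is a limit and all earlier $D_i$ are bases, then so is $D_\delta$.

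Adding fresh indices does not affect these statements. So assume that $D_0\setminus S_0$, each $D_{i+1}\setminus D_i$, and $B\setminus D_\delta$ are $\nu$-cubes. By Remark \ref{room}, $e\rest\Psi(C)$ extends to an isomorphism onto $\Psi(D_0)$, whose domain is obtained by adding a fresh $\nu$-cube to $C$. Extend it along the chain, and then onto $\Psi(B)$, by Corollary \ref{ext}. After composing $e$ with the inverse of this isomorphism, we may assume that $e$ is the identity on $\Psi(C)$, that $A\cap B=C\subseteq D_0$, and that $D_0\setminus C$ is a $\nu$-cube.

Extend $e$ to an automorphism $h$ of $\Psi(\Omega)$, where $\Omega\supseteq A\cup B$ is a $\nu^+$-cube. Write $G_J$ for the group of automorphisms of $\Psi(\Omega)$ that fix $\Psi(J)$ pointwise. We claim that for $D=D_i$:
\begin{equation}\label{product}
h\rest\Psi(A)\text{ is extendible from }(A,C)\text{ to }(\Omega,D)\iff h\in G_DG_A.
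\end{equation}

If $h\in G_DG_A$, then some $g\in G_D$ agrees with $h$ on $\Psi(A)$. Its restriction to a closed set of size $\nu$ containing $A\cup D$ witnesses extendibility.

Conversely, assume extendibility. By Remark \ref{room}, $h\rest\Psi(A)$ extends to an automorphism $g$ of the model of some $(\Omega_1,D')$. Here $\Omega_1\subseteq\Omega$, $D'\supseteq D$, $D'\cap A=C$, and $(\Omega_1,D',A)$ is a $\nu$-cube. Since $g$ fixes $\Psi(C)$ pointwise, Theorem \ref{boundary} gives an automorphism $g'$ that equals $g$ on $\Psi(D')$ and is the identity on $\Psi(A)$. Then $g(g')^{-1}$ extends to an element of $G_D$ that agrees with $h$ on $\Psi(A)$. This proves (\ref{product}).

The right side of (\ref{product}) is preserved when $D$ shrinks, which gives the first statement. It is also equivalent to $h^{-1}\in G_AG_D$. Exchanging the roles of $A$ and $D$ in (\ref{product}), we see that $D$ is a base if and only if $h^{-1}\rest\Psi(D)$ is extendible from $(D,C)$ to $(\Omega,A)$. So the second statement follows from Theorem \ref{continuity}.
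\end{proof}

By a \emph{hull} we mean an elementary submodel $E$ of a sufficiently large fragment of the universe, such that $\mu\le|E|\subseteq E$ and the objects under discussion belong to $E$.

\begin{lem}\label{reflect}
Let $A$ be a cube, let $e:\Psi(A)\to\Psi(B)$ be locally extendible, and let $E$ be a hull with $|E|<|A|$. Then $e$ is locally extendible from $(A,A\cap E)$ to $(B,B\cap E)$ on every subset of $A$ of size at most $|E|$.
\end{lem}
\begin{proof}
Fix a low $\nu\le|E|$. Let $C\subseteq A$ be a $\nu$-cube, and let $D\subseteq B$ have size at most $\nu$ and contain $\supp e[\Psi(C)]$. Call a $\nu$-cube $u\subseteq A\setminus C$ \emph{bad for $(C,D)$} if $e\rest\Psi(C\cup u)$ is not extendible from $(C\cup u,C)$ to $(B,D)$.

There are no $\nu^+$ pairwise disjoint bad sets $u^\alpha$. Otherwise, extend $e\rest\Psi(C\cup\bigcup_\alpha u^\alpha)$ to an isomorphism $h$ between the models of two cubes. Choose $\nu$-cubes $C^+\supseteq C$ and $D^+\supseteq D$ matched by $h$. Some $u^\alpha$ misses $C^+$. Restricting $h$ to a larger matched pair of size $\nu$ shows that $D^+$ is a base for $e\rest\Psi(C\cup u^\alpha)$. By Lemma \ref{base} so is $D$, a contradiction.

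If $C,D\in E$, then $E$ contains a maximal disjoint family of bad sets. Its union has size at most $\nu$, so it is included in $E$. Hence no $u\subseteq A\setminus E$ is bad for $(C,D)$.

Now any subset of $A$ of size at most $\nu$ is contained in a set $C_1\cup u$, where $C_1\subseteq A\cap E$ and $u\subseteq A\setminus E$ are $\nu$-cubes and $C_1$ includes a $\nu$-cube $C_0\in E$. Let $s\subseteq C_1$ be finite and put $C:=C_0\cup s$. For finite $s'\subseteq B\cap E$, the set $\supp e[\Psi(C)]\cup s'$ belongs to $E$, so it is a base for $e\rest\Psi(C\cup u)$. By Lemma \ref{base}, $B\cap E$ is a base too. Apply Corollary \ref{finite-char} over the $\nu$-cube $(C_0\cup u,C_0)$.
\end{proof}

\begin{thm}\label{global}
If $A$ is a cube of size $\nu\ge\mu$, then every locally extendible map $e:\Psi(A)\to\Psi(B)$ is extendible.
\end{thm}
\begin{proof}
We use induction on $\nu$, for all $n$. The case of low $\nu$ is trivial. Otherwise we may assume that $B$ is a $\nu$-cube. Take a continuous chain of hulls $\seq{E_i:i<\nu}$ with $|E_i|=|i|+\mu$ and $E_i\in E_{i+1}$, covering $A$ and $B$. Let $A_i:=A\cap E_i$ and $B_i:=B\cap E_i$. By Lemma \ref{reflect} and the induction hypothesis, $e\rest\Psi(A_{i+1})$ is extendible from $(A_{i+1},A_i)$ to $(B_{i+1},B_i)$.

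We build an increasing continuous chain of isomorphisms $g_i:\Psi(A_i^\ast)\to\Psi(B_i^\ast)$ extending $e\rest\Psi(A_i)$. Here $A_i^\ast$ and $B_i^\ast$ are $|E_i|$-cubes, with $A_i^\ast\cap A=A_i$ and $B_i^\ast\cap B=B_i$. The union of this chain proves the theorem. Local extendibility gives $g_0$.

Given $g_i$, add fresh $|E_i|$-cubes to $A_i^\ast$ and $B_i^\ast$ to get $A^0$ and $B^0$. Then add fresh $|E_i|$-cubes to $A^0\cup A_{i+1}$ and $B^0\cup B_{i+1}$ to get $A^\ast_{i+1}$ and $B^\ast_{i+1}$. By Corollary \ref{ext}, $g_i$ extends to an isomorphism $g:\Psi(A^0)\to\Psi(B^0)$. By Remark \ref{room}, $e\rest\Psi(A_{i+1})$ extends to an isomorphism $h$ between the models of $(A^\ast_{i+1},A^0)$ and $(B^\ast_{i+1},B^0)$.

The automorphism $h^{-1}g$ of $\Psi(A^0)$ is the identity on $\Psi(A_i)$. By Theorem \ref{boundary}, it extends to an automorphism $h'$ of $\Psi(A^\ast_{i+1})$ that is the identity on $\Psi(A_{i+1})$. Let $g_{i+1}:=hh'$.
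\end{proof}

\section{Unions of standard models}

We do not know that $\K$ is categorical in $\chi$. As a substitute, we prove an analog of one of the conditions in \cite{GV17}, namely that unions of chains of saturated models are saturated.

\begin{defin}
A member of $\K$ with $n$ unary predicates is \emph{standard} if it is isomorphic to $\Psi(A)$ for an $n$-colored cube $A$ of size at least $\mu$. Such an isomorphism is a \emph{presentation}. For standard $X\subseteq Y$, write $X\les Y$ if the inclusion is extendible. Write $X\tl Y$ if $Y$ remains standard when $X$ is added as a predicate.
\end{defin}

By Remark \ref{room}, the relation $\les$ does not depend on the presentations. Clearly $X\tl Y$ implies $X\les Y$, which implies $X\lea Y$.

\begin{lem}\label{basic} \
\begin{enumerate}
\item\label{basic-1} The relation $\les$ is transitive. If $X\subseteq Y\les Z$ and $X\les Z$, then $X\les Y$.
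\item\label{basic-2} Assume either that $X\tl Y$, or that $X\les Y$ and $\|X\|<\|Y\|$. Then every presentation of $X$ extends to one of $Y$. So a continuous chain with steps of these kinds has a standard union, which is a $\les$-extension of each term.
\item\label{basic-3} Let $Y$ be the union of a continuous $\tl$-chain of $Y_i\les Z$. If $\|Y_0\|=\|Y\|$ or $\|Y_0\|\ge\mu^{+\omega}$, then $Y\les Z$.
\end{enumerate}
\end{lem}
\begin{proof}
The first two parts follow from Remark \ref{room} and Corollary \ref{ext}. For (\ref{basic-3}), present the chain as $Y_i=\Psi(A_i)$. A subset $J\subseteq\bigcup_iA_i$ of low size can be enlarged so that $J\cap A_0$ is a $|J|$-cube. Theorem \ref{continuity}, applied to the sets $J\cap A_i$, shows that the inclusion of $Y$ is locally extendible. Apply Theorem \ref{global}.
\end{proof}

\begin{thm}\label{union}
Let $\nu\ge\mu^{+\omega}$ and $\delta<\nu^+$. If $\seq{X_i:i<\delta}$ is a $\les$-increasing chain of standard structures of size $\nu$, then its union $X$ is standard and $X_i\les X$ for all $i$.
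\end{thm}
\begin{proof}
We use induction on $\nu$, for all $n$. We may assume that $\delta$ is an infinite regular cardinal. Fix $Y\les X_0$ of low size. It suffices to show that $X$ is standard and $Y\les X$. Indeed, Theorem \ref{global} then gives $X_0\les X$, and the same applies to each tail of the chain. We use Lemma \ref{basic} throughout.

\underline{Case 1}: $\delta=\nu$. Then $\nu>\mu^{+\omega}$. Build a continuous $\tl$-chain $\seq{Y_\alpha:\alpha<\nu}$ with union $X$, such that $Y\subseteq Y_0$, $\mu^{+\omega}\le\|Y_\alpha\|<\nu$, and each $Y_\alpha$ is a $\les$-substructure of some $X_i$. Successor steps use (\ref{basic-2}). Limit steps use (\ref{basic-3}) and the regularity of $\nu$. Then $X$ is standard and $Y\les Y_0\les X$.

\underline{Case 2}: $\delta<\nu=\mu^{+\omega}$. Write $X=\bigcup_{k<\omega}U_k$, where $Y\subseteq U_0$ and the cardinals $|U_k|\ge\delta$ are low and strictly increasing. By induction on $k$, build continuous $\tl$-chains $\seq{Y_i^k:i<\delta}$ of structures of size $|U_k|$, with $Y_i^k\les X_i$. We require $Y_{i+1}^k$ to include $U_k\cap X_{i+1}$ and, if $k>0$, also $Y_i^{k-1}$. Again (\ref{basic-2}) handles successor steps and (\ref{basic-3}) handles limit steps.

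The unions $Y^k$ are standard. By (\ref{basic-1}), $Y_i^{k-1}\les Y_{i+1}^k\les Y^k$, so $Y^{k-1}\les Y^k$ by (\ref{basic-3}). The sizes increase strictly, so $X=\bigcup_kY^k$ is standard. Also $Y\les Y_1^0\les X$.

\underline{Case 3}: $\delta<\nu$ and $\nu>\mu^{+\omega}$. Take a continuous chain of hulls $\seq{E_\alpha:\alpha<\nu}$ covering $X$, with $E_\alpha\in E_{\alpha+1}$ and $|E_\alpha|=|\alpha|+\delta+\mu^{+\omega}$. Let $E_0$ contain $Y$ and presentations of all the $X_i$.

For fixed $\alpha$, the pairs $(X_i\cap E_{\alpha+1},X_i\cap E_\alpha)$ are standard structures with $n+1$ predicates. They form a $\les$-chain by Lemma \ref{reflect} and Theorem \ref{global}. By the induction hypothesis, $X\cap E_\alpha\tl X\cap E_{\alpha+1}$. So $X$ is standard. Using the induction hypothesis once more, $Y\les X_0\cap E_0\les X\cap E_0\les X$.
\end{proof}

\section{The categoricity transfer}

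From now on there are no colors. Let $\sea:=\Psi(\Omega)$, where $|\Omega|$ exceeds all other cardinals under consideration. By Lemma \ref{basic}(\ref{basic-2}) and renaming, every isomorphism between smaller standard $\les$-substructures of $\sea$ extends to an automorphism of $\sea$. We say that two elements are \emph{conjugate over $J$} if an automorphism of $\sea$ that fixes $\Psi(J)$ pointwise sends one to the other.

\begin{lem}\label{tame}
Let $J_0\subseteq J\subseteq\Omega$ with $\mu\le|J_0|\le|J|<|\Omega|$. Let $a,b\in\sea$ with $\supp(ab)\cap J\subseteq J_0$. If $a,b$ are conjugate over $J_0$, then they are conjugate over $J$.
\end{lem}
\begin{proof}
Choose $D\supseteq J$ such that $(\Omega,D)$ is a cube and $D\cap\supp(ab)\subseteq J_0$. Apply Lemma \ref{stretch}, with $\nu=\kappa$, to $(\Omega,J_0)$ and $(\Omega,D)$.
\end{proof}

\begin{lem}\label{minimal}
There are $J_0\subseteq\Omega$ of size $\mu$ and a conjugacy class $P$ over $J_0$, disjoint from $\Psi(J_0)$, with the following property. For every $J\supseteq J_0$ with $|J|<|\Omega|$, all elements of $P\setminus\Psi(J)$ are conjugate over $J$.
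\end{lem}
\begin{proof}
Suppose not. By Lemma \ref{tame}, each failure is witnessed by a set $J$ of size $\mu$. We build increasing sets $J_k$ of size $\mu$ and elements $a_k\notin\Psi(J_k)$. Given $J_k$ and $a_k$, let $J_{k+1}$ witness the failure for the class of $a_k$ over $J_k$. By renaming, find $a_k^\ast$ in this class with $\supp(a_k^\ast)\cap J_{k+1}\subseteq J_k$. Choose $a_{k+1}\notin\Psi(J_{k+1})$ in the same class, not conjugate to $a_k^\ast$ over $J_{k+1}$.

Let $h_k$ be an automorphism that fixes $\Psi(J_k)$ pointwise and sends $a_{k+1}$ to $a_k$. The maps $h_0\cdots h_{k-1}\rest\Psi(J_k)$ form an increasing chain. By Theorem \ref{continuity}, their union extends to an automorphism $h$ of $\sea$. Then $a:=h^{-1}(a_0)$ is conjugate to $a_k$ over $J_k$ for every $k$.

Choose $k$ such that the finite set $\supp(a)\cap\bigcup_lJ_l$ is included in $J_k$. By Lemma \ref{tame}, $a$ and $a_k^\ast$ are conjugate over $J_{k+1}$. Hence so are $a_{k+1}$ and $a_k^\ast$, a contradiction.
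\end{proof}

Fix such $J_0$ and $P$, and let $M_\ast:=\Psi(J_0)$. Suppose $M$ is standard, $M_\ast\les M$, and $\|M\|>\mu$. Then $M$ is isomorphic over $M_\ast$ to $\Psi(J)$, for any $J\supseteq J_0$ of size $\|M\|$. Let $P(M)$ be the preimage of $P$ under an extendible embedding of $M$ into $\sea$ over $M_\ast$. This does not depend on the embedding, so $P(M)=P(N)\cap M$ whenever $M\les N$. Moreover $|P(M)|=\|M\|$, since renaming gives $\|M\|$ elements of $P\cap\Psi(J)$ with distinct supports.

\begin{lem}\label{vaught}
If $M_\ast\les M\les N$, $\|M\|\ge\chi$, and $M\ne N$, then $P(M)\ne P(N)$.
\end{lem}
\begin{proof}
Suppose $P(M)=P(N)$. Intersecting with a hull, we may assume that both models have size $\chi$. Build a strictly $\les$-increasing continuous chain $\seq{M_\alpha:\alpha<\lambda}$ of standard models of size $\chi$, with $M_0=M$ and $P(M_\alpha)=P(M)$. At a successor step, transport $N$ along an isomorphism $M\cong M_\alpha$ over $M_\ast$. At a limit step, use Theorem \ref{union}.

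The union $M_\lambda$ has size $\lambda$, so by categoricity we may identify it with $\Psi(\lambda)$. For a club of $\alpha$, we have $M_\alpha=\Psi(\alpha)$, and so $M_\alpha\les M_\lambda$. Hence $P(M_\lambda)=P(M)$ has size $\chi$. This contradicts $|P(M_\lambda)|=\lambda$.
\end{proof}

\begin{lem}\label{universal}
Assume that $\K$ is categorical in $\nu\ge\lambda$. If $\seq{M_i:i\le\nu}$ is a strictly increasing continuous chain in $\K_\nu$, then $M_\nu$ is universal over $M_0$.
\end{lem}
\begin{proof}
All members of $\K_\nu$ are standard. By Lemma \ref{plain} and Theorem \ref{global}, all $\K$-embeddings between them are extendible. We may assume that $M_\ast\les M_0$.

Let $M_0\lea N_0\in\K_\nu$. We build a continuous chain $\seq{N_i:i\le\nu}$ in $\K_\nu$ and an increasing continuous chain of embeddings $f_i:M_i\to N_i$, with $f_0$ the inclusion. At step $i$ we consider an element $b\in P(N_i)$. By bookkeeping, every element of $\bigcup_{i<\nu}P(N_i)$ is considered at some step.

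Regard $N_i$ as a $\les$-substructure of $\sea$ over $M_\ast$, and extend $f_i$ to an extendible embedding $f_{i+1}:M_{i+1}\to\sea$. By Lemma \ref{vaught}, there is $c\in P(M_{i+1})\setminus M_i$. If $b\notin f_i[M_i]$, then Lemma \ref{minimal} lets us arrange that $f_{i+1}(c)=b$. Let $N_{i+1}\lea\sea$ have size $\nu$ and include $N_i$ and $f_{i+1}[M_{i+1}]$.

At the end, $P(N_\nu)\subseteq f_\nu[M_\nu]$. By Lemma \ref{vaught}, $f_\nu$ is onto. So $f_\nu^{-1}$ embeds $N_0$ into $M_\nu$ over $M_0$.
\end{proof}

We now state the main results with their hypotheses in full.

\begin{thm}\label{main}
Let $\K$ be an AEC categorical in a successor cardinal $\lambda$. Assume either that $\lambda>H_1$, or that $\LS(\K)=\aleph_0$, $\K$ has arbitrarily large models, and $\lambda>\beth_{\omega_1}$. Then $\K$ is categorical in every $\lambda'\ge\lambda$.
\end{thm}
\begin{proof}
Hypothesis \ref{hyp} holds, and $\K$ has models in all cardinals above $\lambda$. Let $\lambda'>\lambda$, and assume by induction that $\K$ is categorical in every cardinal in $[\lambda,\lambda')$.

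Let $N\in\K_{\lambda'}$, and let $M\lea N$ have size $\nu\in[\lambda,\lambda')$. There is a strictly increasing continuous chain of length $\nu+1$ in $\K_\nu$ that starts at $M$ and lies inside $N$. By Lemma \ref{universal}, $N$ contains a universal extension of $M$ of size $\nu$. Repeating this $\omega$ times gives a $(\nu,\omega)$-limit model over $M$ inside $N$, and it can be made to contain any given element.

So $N$ is the union of a continuous chain $\seq{N_\alpha:\alpha<\lambda'}$, where $\|N_\alpha\|=|\alpha|+\lambda$ and $N_{\alpha+1}$ is $(\|N_\alpha\|,\omega)$-limit over $N_\alpha$. Resolve a second model $N'\in\K_{\lambda'}$ in the same way. Categoricity in $\lambda$ gives $N_0\cong N_0'$. By the usual back-and-forth argument for limit models of length $\omega$, every isomorphism $N_\alpha\cong N_\alpha'$ extends to an isomorphism $N_{\alpha+1}\cong N_{\alpha+1}'$. Taking unions at limits gives $N\cong N'$.
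\end{proof}

\begin{cor}\label{main-tame}
Under the hypotheses of Theorem \ref{main}, $\K_{\ge\lambda}$ has a monster model and is $\lambda$-tame.
\end{cor}
\begin{proof}
Every model in $\K_{\ge\lambda}$ is standard. Every $\K$-embedding between such models is extendible, by Lemma \ref{plain} and Theorem \ref{global}. Thus any such model embeds into a sufficiently large $\sea$, and any two embeddings of it differ by an automorphism of $\sea$. This gives amalgamation and joint embedding. It also identifies Galois types over $\Psi(J)$, for $|J|\ge\lambda$, with conjugacy classes over $J$. Tameness now follows from Lemma \ref{tame} with $|J_0|=\lambda$.
\end{proof}

\begin{cor}\label{main-sentence}
A sentence of $\Ll_{\omega_1,\omega}$ in a countable vocabulary that is categorical in a successor $\lambda>\beth_{\omega_1}$ is categorical in every $\lambda'\ge\lambda$.
\end{cor}
\begin{proof}
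Its models, ordered by elementarity for a countable fragment containing it, form an AEC with L\"owenheim--Skolem number $\aleph_0$. It has arbitrarily large models by \cite{Mor65}. Apply Theorem \ref{main}.
\end{proof}

\section{Future work}\label{future}

We used that $\lambda$ is a successor in two places. Lemma \ref{elementary} needs the small subsets of a model of size $\lambda$ to be covered by $\lambda$ many sets of size less than $\lambda$. Lemma \ref{vaught} stretches a Vaughtian pair by only one cardinal. At a limit cardinal, the latter step should require a construction of prime models over cubes, as in \cite{SV24}.

\begin{question}
If $\K$ is categorical in a limit cardinal $\lambda\ge H_1$, is it categorical in every $\lambda'\ge\lambda$?
\end{question}

The example in Fact \ref{state}(\ref{state-2}) is categorical from $\beth_{(2^{\aleph_1})^+}$ on, while Theorem \ref{boundary} holds from a cardinal far below $H_1$. This suggests asking whether the threshold of \cite{She99} remains valid without amalgamation.

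\begin{question}
Let $H_2:=\beth_{(2^{H_1})^+}$. If $\K$ is categorical in a successor above $H_2$, is it categorical in every cardinal greater than or equal to $H_2$?
\end{question}

\end{document}
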